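\documentclass[12pt,fleqn]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[margin=22mm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Small energy Ginzburg-Landau minimizers in rough media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove $\eta$-ellipticity for minimizers of the Ginzburg-Landau energy with
bounded measurable coefficients, in every dimension $N\ge3$. For $N=3$ it holds
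below the optimal threshold $2\pi|\ln\ve|$, whatever the contrast of the medium.
The proof needs no monotonicity formula and applies to quasi-minimizers. It
yields the Hausdorff convergence of pinned vortices to a rectifiable set, and a
Liouville theorem for ground states of the XY model on $\Z^N$.
\end{abstract}

\section{Introduction and main results}

The energy of an inhomogeneous superconductor in $\Omega\subset\R^N$, $N\ge3$,
is modelled by
\begin{equation}\label{eq:F}
F_\ve(u;\Omega)=\int_\Omega\frac12\sum_{i,k}a_{ik}(x)\,\partial_iu\cdot\partial_ku
+\frac{b(x)}{4\ve^2}(1-|u|^2)^2\,,\qquad u:\Omega\to\C\,.
\end{equation}
We assume only that the symmetric matrix $a$ and the function $b$ are measurable,
with
\begin{equation}\label{eq:coef}
\mathrm{Id}\le a\le\Lambda\,\mathrm{Id}\,,\qquad 1\le b\le\Lambda\,.
\end{equation}
They may depend on $\ve$ in any way. A \emph{minimizer} is understood with
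respect to compactly supported perturbations. When $a=\mathrm{Id}$ and $b=1$ we
write $E_\ve$ for $F_\ve$. The main example comes from pinning, where the
potential is $(p(x)^2-|w|^2)^2/4\ve^2$ with $0<p_0\le p\le1$. Following Lassoued
and Mironescu~\cite{LM}, one writes $w=U_\ve u$, where $U_\ve\in[p_0,1]$ is the
positive minimizer. This leads to the energy $p_0^2F_{\ve/p_0}(u)$, with
$a=(U_\ve/p_0)^2\,\mathrm{Id}$ and $b=(U_\ve/p_0)^4$.

In the homogeneous case the analysis of vortices rests on $\eta$-ellipticity: if
the energy in the unit ball is less than $\eta|\ln\ve|$, then $|u|$ is close to
$1$ at the centre. This goes back to Rivi\`ere~\cite{R}, and was extended by Lin
and Rivi\`ere~\cite{LR} and by Bethuel, Brezis and Orlandi~\cite{BBO}. Sandier
and Shafrir~\cite{SS} obtained the optimal threshold $2\pi$ for minimizers in
$\R^3$. Pigati and Stern~\cite{PS} later found it for all solutions in all
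dimensions. Each of these proofs uses the monotonicity formula.

That formula is lost when the coefficients jump or oscillate rapidly. In his
study of pinning in dimension three, Dos Santos~\cite{DS} pointed out that an
$\eta$-ellipticity theorem is needed to locate the vortices. He also observed
that the known method would require a uniform Lipschitz bound on $U_\ve$, which
is false. To our knowledge the question has remained open. The variational
substitutes found since then concern other situations. Golovaty, Mironescu and
Sternberg~\cite{GMS} treat anisotropic energies in the plane. Contreras and
Lamy~\cite{CL} allow $C^1$ anisotropic coefficients, but in the regime of bounded
energy. Canevari~\cite{C} and Canevari, Fu and Wang~\cite{CFW} reach logarithmic
energies for homogeneous models whose vacuum manifold has finite fundamental
group, which excludes the circle. We prove:

\begin{theorem}\label{th:eta}
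There is $\gamma_0=\gamma_0(N,\Lambda)>0$, with $\gamma_0=2\pi$ when $N=3$, such
that the following holds. Given $\gamma<\gamma_0$ and $\lambda>0$, one can find
$\ve_1=\ve_1(N,\Lambda,\gamma,\lambda)>0$ such that every minimizer $u$ of $F_\ve$
in $B_1$, with $\ve\le\ve_1$ and $F_\ve(u;B_1)\le\gamma|\ln\ve|$, satisfies
\begin{equation*}
\big||u(0)|-1\big|\le\lambda\,.
\end{equation*}
\end{theorem}

The straight vortex in the homogeneous medium shows that $2\pi$ cannot be
increased. For $N\ge4$ we do not determine the best $\gamma_0$. In contrast with
\cite{BBO,PS}, minimality cannot be dropped; see Remark~\ref{rem:ex}.

Theorem~\ref{th:eta} follows from a statement in which no equation appears. For
a compact set $W$ let $W^\delta=\{x:\dist(x,W)\le\delta\}$. Given $Q\ge1$, we call
$u\in H^1_{\rm loc}\cap L^4_{\rm loc}(\Omega;\C)$ a \emph{$Q$-minimizer} of $E_\ve$
in $\Omega$ if
\begin{equation}\label{eq:Q}
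E_\ve(u;W)\le Q\,E_\ve(v;W^{Q\ve})
\end{equation}
for every compact $W$ with $W^{Q\ve}\subset\Omega$ and every
$v\in H^1_{\rm loc}(\Omega;\C)$ equal to $u$ outside $W$. Minimizers of $F_\ve$ are
$\Lambda$-minimizers of $E_\ve$. The margin $Q\ve$ lets us include lattice models.
A $Q$-minimizer need not be continuous, so the conclusion is phrased in terms of
the energy. We write $E=E_1$.

\begin{theorem}\label{th:Q}
There is $\gamma_0=\gamma_0(N,Q)>0$, with $\gamma_0=2\pi$ when $N=3$, such that the
following holds. Given $\gamma<\gamma_0$ and $\lambda>0$, one can find
$R_1=R_1(N,Q,\gamma,\lambda)$ such that every $Q$-minimizer $u$ of $E$ in $B_R$,
with $R\ge R_1$ and $E(u;B_R)\le\gamma R^{N-2}\ln R$, satisfies
$E(u;B_1)\le\lambda$. In particular, a $Q$-minimizer of $E$ in $\R^N$ with
\begin{equation*}
\liminf_{R\to\infty}\frac{E(u;B_R)}{R^{N-2}\ln R}<\gamma_0
\end{equation*}
is constant.
\end{theorem}

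Next we locate the vortices. By Jerrard and Soner~\cite{JS} and Alberti, Baldo
and Orlandi~\cite{ABO}, a sequence with logarithmic energy has, along a
subsequence, a limiting energy measure $\nu$ and a limiting vorticity $T$, which
is an integral $(N-2)$-cycle (Lemma~\ref{lem:JS}). By itself this does not rule
out vortices far from the support of $T$.

\begin{theorem}\label{th:S}
Let $\Omega$ be bounded and open, and let $u_n$ be $Q$-minimizers of $E_{\ve_n}$ in
$\Omega$, with $\ve_n\to0$ and $E_{\ve_n}(u_n;\Omega)\le L|\ln\ve_n|$. Assume that
they have limiting energy $\nu$ and limiting vorticity $T$, and put $S=\supp T$.
\begin{enumerate}
\item[(i)] If $x\in S$ and $B_r(x)\Subset\Omega$, then $\nu(B_r(x))\ge\eta r^{N-2}$,
where $\eta=\eta(N,Q)>0$.
\item[(ii)] $S$ is $(N-2)$-rectifiable, and $\HH^{N-2}\llcorner S\le|T|\le\nu/\pi$.
\item[(iii)] $\ve_n^{2-N}E_{\ve_n}(u_n;B_{\ve_n}(x))\to0$ locally uniformly for
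$x\in\Omega\setminus S$.
\item[(iv)] Suppose that each $u_n$ minimizes an energy \eqref{eq:F}, with
coefficients satisfying \eqref{eq:coef}. Then $|u_n|\to1$ locally uniformly in
$\Omega\setminus S$, and the sets $\{|u_n|\le1/2\}$ converge to $S$ locally in the
Hausdorff sense.
\end{enumerate}
\end{theorem}

These are analogues, in codimension two, of the density estimates of Caffarelli
and C\'ordoba~\cite{CC} for scalar phase transitions. The latter were extended to
quasi-minimizers by Farina and Valdinoci~\cite{FV}.

The monotonicity formula is also unavailable on a lattice. The ferromagnetic XY
model assigns to a configuration $w:\Z^N\to S^1$ the energy
\begin{equation*}
H(w;B_R)=\frac12\sum_{\{x,y\}\subset B_R,\ |x-y|=1}J_{xy}|w_x-w_y|^2\,,
\qquad 1\le J_{xy}\le\Lambda\,.
\end{equation*}
A \emph{ground state} is a configuration whose energy cannot be lowered by
changing finitely many spins.

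\begin{corollary}\label{cor:XY}
There is $\gamma_1=\gamma_1(N,\Lambda)>0$, with $\gamma_1=2\pi$ when $N=3$, such that
every non-constant ground state satisfies
$\liminf_{R\to\infty}H(w;B_R)/(R^{N-2}\ln R)\ge\gamma_1$.
\end{corollary}

The strategy comes from Sandier and Shafrir~\cite{SS}. They show that a sphere of
small energy carries no net vortex, so that the map can be given a phase after a
cheap modification in a thin layer. They then compare $u$ with the harmonic
extension of this phase, and propagate the resulting inequality to small scales.
Their explanation of the number $2\pi$, that vortices meet a sphere in pairs, is
also ours. However, their inequality is useful only because a certain constant is
less than $1$, and this is destroyed by the factor $Q$. We therefore make the
comparison on an \emph{arbitrary} open set and with an \emph{arbitrary} phase. The
constant then becomes irrelevant. The limiting phase turns out to be a scalar
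quasi-minimizer, and De Giorgi's theorem supplies the decay.

The comparison is the next proposition. In it, $E_n=E_{\ve_n}(u_n;B_1)$, the
measure $\mu$ is the limit of the energy densities divided by $E_n$, and $\psi$ is
the limit of the phases divided by $\sqrt{E_n}$. They are defined in
Lemma~\ref{lem:split}.

\begin{proposition}\label{prop}
Let $u_n$ be $Q$-minimizers of $E_{\ve_n}$ in $B_1$, with $\ve_n\to0$ and
$0<E_n\le L|\ln\ve_n|$, and with limits $T$, $\mu$, $\psi$. Assume that
$\supp T\subset K$, where $K\subset B_1$ is either empty, or compact and
star-shaped about the origin. Then
\begin{equation}\label{eq:prop}
\mu(A)\le C_NQ\int_A|\nabla(\psi+\zeta)|^2
\end{equation}
for every open set $A$ with $K\subset A\Subset B_1$ and every
$\zeta\in C_c^\infty(A)$.
\end{proposition}

The transition layer is built on a grid, by the method of Luckhaus~\cite{Lu}.
That method was adapted to logarithmic energies in \cite{C,CFW}.

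\section{Notation and preliminary facts}\label{sec:notation}

Balls are denoted by $B_r(x)$, and $B_r=B_r(0)$. We put
\begin{equation*}
e_\ve(u)=\frac12|\nabla u|^2+\frac1{4\ve^2}(1-|u|^2)^2\,,\qquad
j(u)=u_1\nabla u_2-u_2\nabla u_1\,.
\end{equation*}
If $\sigma$ is a $k$-dimensional cube or the boundary of a cube, $E_\ve(u;\sigma)$
is the energy on $\sigma$ computed with tangential derivatives only. The curl of a
vector field is regarded as a $2$-form, or as an $(N-2)$-current. If $u$ is a
$Q$-minimizer of $E_\ve$ in $B_r(x)$, then $u(x+r\,\cdot)$ is a $Q$-minimizer of
$E_{\ve/r}$ in $B_1$, with energy $r^{2-N}E_\ve(u;B_r(x))$.

We begin with the compactness theorem for Jacobians
(\cite[Theorem~5.2]{JS}; see also \cite{ABO}).

\begin{lemma}\label{lem:JS}
Let $\Omega$ be bounded, $\ve_n\to0$ and $E_{\ve_n}(u_n;\Omega)\le L|\ln\ve_n|$.
Along a subsequence, $e_{\ve_n}(u_n)/|\ln\ve_n|$ converges weakly$^*$ to a measure
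$\nu$, and $\curl j(u_n)\to2\pi T$ in $(C_c^{0,\beta}(\Omega))^*$ for every
$\beta\in(0,1]$. Here $T$ is an integer multiplicity rectifiable $(N-2)$-current
without boundary in $\Omega$, and $\pi|T|\le\nu$.
\end{lemma}

We use it to extract a phase. For a given sequence $u_n$ we set
\begin{equation*}
\tilde u_n=\frac{u_n}{\max(1,|u_n|)}\,,\qquad j_n=j(\tilde u_n)\,,\qquad
\delta_n=\min\big(1,\sqrt{E_n}\big)\,.
\end{equation*}

\begin{lemma}\label{lem:split}
Let $\ve_n\to0$ and $0<E_n=E_{\ve_n}(u_n;B_1)\le L|\ln\ve_n|$, and suppose that
$\curl j(u_n)\to2\pi T$ as distributions. Along a subsequence,
$e_{\ve_n}(u_n)/E_n$ converges weakly$^*$ in $B_1$ to a measure $\mu$, and
$j_n=\nabla\varphi_n+\omega_n$, where
\begin{equation*}
\varphi_n/\sqrt{E_n}\rightharpoonup\psi\ \text{ in }H^1(B_1)\,,\qquad
\omega_n\to\omega\ \text{ in }L^1(B_1)\,,\qquad\curl\omega=2\pi T\,.
\end{equation*}
If $T=0$, then $\|\omega_n\|_{L^1}=o(\delta_n)$. If $T\ne0$, then $E_n\to\infty$.
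In both cases
\begin{equation}\label{eq:lsc}
|\nabla\psi|^2\,dx\le2\mu\,.
\end{equation}
\end{lemma}

\begin{proof}
The energy of $\tilde u_n$ is at most $E_n$, and
\begin{equation*}
\|j(u_n)-j_n\|_{L^1}\le\big\|1-|u_n|^2\big\|_{L^2}\|\nabla u_n\|_{L^2}
\le C\ve_nE_n\to0\,.
\end{equation*}
Fix $1<p<N/(N-1)$, so that $W_0^{1,p'}(B_1)$ embeds in a H\"older space. By
Lemma~\ref{lem:JS} applied to $\tilde u_n$, we have $\curl j_n\to2\pi T$ in
$W^{-1,p}(B_1)$. Also
$\|\curl j_n\|_{W^{-1,p}}\le C\|\curl j_n\|_{L^1}\le CE_n$.

On a ball there are bounded linear operators $P_1:L^2\to H^1$ and
$P_2:W^{-1,p}\to L^p$ such that $X=\nabla P_1X+P_2\curl X$ for all $X\in L^2$.
These are the regularized Poincar\'e operators of \cite{CM}. Take
$\varphi_n=P_1j_n$ and $\omega_n=P_2\curl j_n$. Since
$|j_n|^2\le2e_{\ve_n}(u_n)$, the stated convergences hold along a subsequence.

If $T=0$, then $\|\omega_n\|_{L^1}$ is both $o(1)$ and $O(E_n)$, hence
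$o(\delta_n)$. If $T\ne0$, then $E_n\ge c|\ln\ve_n|$ for large $n$, by
Lemma~\ref{lem:JS}. In either case $\omega_n/\sqrt{E_n}\to0$ in $L^1$. Hence
$j_n/\sqrt{E_n}\rightharpoonup\nabla\psi$ in $L^2$, and \eqref{eq:lsc} follows by
lower semicontinuity.
\end{proof}

The third fact is De Giorgi's theorem for quasi-minima, due to Giaquinta and
Giusti~\cite{GG}.

\begin{lemma}\label{lem:DG}
Let $\psi\in H^1(B_1;\R)$ satisfy
\begin{equation}\label{eq:qmin}
\int_A|\nabla\psi|^2\le Q'\int_A|\nabla(\psi+\zeta)|^2
\end{equation}
for all open $A\Subset B_1$ and all $\zeta\in C_c^\infty(A)$. There are $C$ and
$\alpha>0$, depending only on $N$ and $Q'$, such that
$\int_{B_r}|\nabla\psi|^2\le Cr^{N-2+2\alpha}\int_{B_1}|\nabla\psi|^2$ for $r<1$.
\end{lemma}

\begin{proof}
By density, \eqref{eq:qmin} holds for $\zeta\in H^1_0(A)$. In particular it holds
with $A=\{\zeta\ne0\}$ when $\zeta$ is Lipschitz with compact support. A general
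$\zeta\in H^1$ with compact support is the $H^1$ limit of Lipschitz functions
$\zeta_k$, supported in a fixed compact set, with $|\{\zeta_k\ne\zeta\}|\to0$. So
\eqref{eq:qmin} holds with $A=\{\zeta\ne0\}$ for all such $\zeta$. The estimate is
now the H\"older estimate of \cite{GG} combined with Caccioppoli's inequality.
\end{proof}

For minimizers of \eqref{eq:F}, small energy at the core scale gives pointwise
information.

\begin{lemma}\label{lem:point}
For each $\lambda>0$ there is $\lambda'=\lambda'(N,\Lambda,\lambda)>0$ such that a
minimizer $u$ of $F_1$ in $B_1$ with $E(u;B_1)\le\lambda'$ satisfies
$\big||u(0)|-1\big|\le\lambda$.
\end{lemma}

\begin{proof}
Take $\lambda'\le1$, so that $\|u\|_{L^2(B_1)}\le C$. We have
$-\dv(a\nabla u)=b(1-|u|^2)u$. For each unit vector $e\in\R^2$, the function
$(u\cdot e-1)^+$ is therefore a subsolution of $\dv(a\nabla\,\cdot)=0$. By
\cite[Theorem~8.17]{GT}, $|u|\le C$ in $B_{3/4}$. By \cite[Theorem~8.24]{GT}, $u$ is
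bounded in a H\"older space on $B_{1/2}$, with constants depending only on $N$ and
$\Lambda$. The claim follows from $\int_{B_1}(1-|u|^2)^2\le4\lambda'$.
\end{proof}

\begin{remark}\label{rem:ex}
Theorem~\ref{th:eta} is false for general solutions, even with scalar $a$. Let
$U:[0,\infty)\to(-1,1)$ be smooth, with $U'>0$ on $(0,\infty)$, $U=r^2-\frac12$ near
$0$ and $U=1-e^{-r}$ for large $r$. Put $b=1$ where $U\ge0$. Where $U<0$, let $b$
be the positive constant for which $\int_0^\infty r^{N-1}bU(1-U^2)\,dr=0$. Define
\begin{equation*}
a(r)=-\frac1{r^{N-1}U'(r)}\int_0^rs^{N-1}bU(1-U^2)\,ds\,.
\end{equation*}
This function is continuous and positive, with positive finite limits at $0$ and
$\infty$. After multiplying $a$ and $b$ by a common constant, \eqref{eq:coef} holds
for some $\Lambda$. Then $u=U(|x|)$ solves $-\dv(a\nabla u)=b(1-|u|^2)u$, has finite
energy and vanishes on a sphere. Translating and rescaling gives solutions with
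$u(0)=0$ and $F_\ve(u;B_1)=O(\ve^{N-2})$.
\end{remark}

\section{Proof of Proposition~\ref{prop}}

We first record how a single cell is filled.

\begin{lemma}\label{lem:cell}
Let $\sigma$ be a cube of dimension $k\ge2$ and side $h\ge\ve$, and let
$g\in H^1(\partial\sigma;\C)$. If $k=2$, assume that $g=\rho e^{i\Phi}$ with
$\frac12\le\rho\le2$ and $\Phi\in H^1(\partial\sigma;\R)$. Then $g$ has an extension
$v\in H^1(\sigma;\C)$ with
\begin{equation*}
E_\ve(v;\sigma)\le C_k\,h\,E_\ve(g;\partial\sigma)\,.
\end{equation*}
\end{lemma}

\begin{proof}
Place the centre of $\sigma$ at the origin, and write its points as $tz$ with
$z\in\partial\sigma$ and $0\le t\le1$. If $k\ge3$, take $v(tz)=g(z)$. The estimate
holds because $\int_0^1t^{k-3}\,dt<\infty$. If $k=2$, let $\bar\Phi$ be the mean of
$\Phi$ and take
\begin{equation*}
v(tz)=\big(1+t(\rho(z)-1)\big)\exp\Big(i\big(\bar\Phi+t(\Phi(z)-\bar\Phi)\big)\Big)\,.
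\end{equation*}
Since $h\ge\ve$,
\begin{equation*}
e_\ve(v)(tz)\le C\big(|\rho'|^2+|\Phi'|^2+h^{-2}|\Phi-\bar\Phi|^2
+\ve^{-2}(1-\rho)^2\big)(z)\,.
\end{equation*}
We conclude by Poincar\'e's inequality on $\partial\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop}]
Write $\psi'=\psi+\zeta$. Constants $C$ depend only on $N$. There are four steps.

\medskip
\noindent\underline{Step 1:} A phase outside $K$.

\smallskip
If $T=0$ we may take $K=\emptyset$, and we put $\varphi_n^*=\varphi_n$. If $T\ne0$,
the set $B_1\setminus K$ retracts radially onto a spherical shell, so it is simply
connected. There $\curl\omega=0$, hence $\omega=\nabla\chi$ with
$\chi\in W^{1,1}_{\rm loc}(B_1\setminus K)$. We then put
$\varphi_n^*=\varphi_n+\chi$, and recall that $E_n\to\infty$. In both cases
Lemma~\ref{lem:split} gives
\begin{equation}\label{eq:phase}
\|j_n-\nabla\varphi_n^*\|_{L^1(B_1\setminus K)}=o(\delta_n)\,,\qquad
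\varphi_n^*/\sqrt{E_n}\to\psi\ \text{ in }L^1_{\rm loc}(B_1\setminus K)\,.
\end{equation}

\medskip
\noindent\underline{Step 2:} Choice of a grid and of a layer.

\smallskip
Fix a nonempty compact set $G$ with $K\cup\supp\zeta\subset G\subset A$, and
$d_0>0$ with $G^{d_0}\subset A$. Let $d=\dist(\cdot,G)$. Fix a small $h>0$, and put
$\ell=\sqrt N\,h$ and $M=\lfloor d_0/(5\ell)\rfloor-1$. The layers
\begin{equation*}
\Sigma_m=\{|d-5m\ell|\le2\ell\}\,,\qquad m=1,\dots,M\,,
\end{equation*}
are disjoint compact subsets of $G^{d_0}\setminus G$. Let $D$ be their union if
$K\ne\emptyset$. If $K=\emptyset$, let $D$ be a closed ball centred at $0$ with
$A\subset D\subset B_1$. Until the last paragraph of the proof, $h$ is fixed, and
$o(\cdot)$ refers to $n\to\infty$.

A \emph{cell} is a closed face, of any dimension, of the cubical grid with
vertices $y+h\Z^N$. Cells of dimension $N$ are called cubes. For a cell $\sigma$ of
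dimension $k\ge1$, set $\mathcal E_n(\sigma)=h^{N-k}E_{\ve_n}(u_n;\sigma)$. For
almost every $y\in[0,h)^N$, the restrictions of $u_n$ to the cells in $B_1$ belong
to $H^1$ and have matching traces. Moreover $\psi'$ and $\varphi_n^*$ are absolutely
continuous on the edges contained in $A$ and in $D$, respectively. By Fubini's
theorem, Markov's inequality and \eqref{eq:phase}, we can choose such a $y=y_n$
with
\begin{align}
&\sum_{\sigma\subset B_1}\mathcal E_n(\sigma)\le CE_n\,,\label{eq:g1}\\
&\sum_{\text{edges }\sigma\subset A}h^{N-1}\int_\sigma|\nabla\psi'|^2
\le C\int_A|\nabla\psi'|^2\,,\label{eq:g2}\\
&\sum_{\text{edges }\sigma\subset D}\int_\sigma|j_n-\nabla\varphi_n^*|=o(\delta_n)\,,
\label{eq:g3}\\
&\sum_{\text{vertices }x\in D}\big|\varphi_n^*(x)-\sqrt{E_n}\,\psi(x)\big|
=o\big(\sqrt{E_n}\big)\,.\label{eq:g4}
\end{align}
By \eqref{eq:g1} there is $m=m_n\in\{1,\dots,M\}$ such that
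\begin{equation}\label{eq:layer}
\sum_{\sigma\subset\Sigma_m}\mathcal E_n(\sigma)\le CE_n/M\,.
\end{equation}

\medskip
\noindent\underline{Step 3:} Lifting $u_n$ on the edges.

\smallskip
Let $\sigma\subset B_1$ be an edge, and let $f=1-|u_n|$. Once $\ve_n\le h$, we have
\begin{equation}\label{eq:mod}
\max_\sigma f^2\le\frac1h\int_\sigma f^2+2\int_\sigma|f||f'|
\le C\ve_nE_{\ve_n}(u_n;\sigma)\,.
\end{equation}
The right-hand side tends to $0$, by \eqref{eq:g1} and $E_n\le L|\ln\ve_n|$. So for
large $n$ we can write $u_n=\rho e^{i\vartheta}$ on $\sigma$, with
$\frac12\le\rho\le2$. If $\tau$ is the unit tangent, then
$j_n\cdot\tau=\min(\rho,1)^2\vartheta'$. Therefore
\begin{equation*}
\int_\sigma|\vartheta'-j_n\cdot\tau|\le C\int_\sigma|1-\rho|\,|\partial_\tau u_n|
\le C\ve_nE_{\ve_n}(u_n;\sigma)=o(\delta_n)\,.
\end{equation*}
In view of \eqref{eq:g3}, the increments of $\vartheta$ and of $\varphi_n^*$ along
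any edge in $D$ differ by $o(\delta_n)$.

Let $\Gamma$ be the graph formed by the edges contained in $D$. The number of its
edges is bounded independently of $n$. The total increment of the phase of $u_n$
around a simple cycle of $\Gamma$ lies in $2\pi\Z$ and is $o(1)$. Hence it vanishes
for large $n$. Thus $u_n=|u_n|e^{i\vartheta_n}$ on $\Gamma$, with $\vartheta_n$
continuous. At the vertices of each component of $\Gamma$, the difference
$\vartheta_n-\varphi_n^*$ equals a constant up to $o(\delta_n)$. Adding multiples of
$2\pi$ to $\vartheta_n$, we may take these constants in $[0,2\pi)$.

If $K=\emptyset$, then $D$ is a ball and $\Gamma$ is connected, and we call the
constant $c_n$. Otherwise $E_n\to\infty$, so the constants are $o(\sqrt{E_n})$, and
we set $c_n=0$. In either case \eqref{eq:g4} gives
\begin{equation}\label{eq:lift}
\vartheta_n(x)=c_n+\sqrt{E_n}\,\psi(x)+o\big(\sqrt{E_n}\big)
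\quad\text{at all vertices }x\text{ of }\Gamma\,.
\end{equation}

\medskip
\noindent\underline{Step 4:} The test function.

\smallskip
Let $Z$ be the set of vertices at which $d<5m\ell$. Call a cell \emph{free} if it
has a vertex in $Z$, and \emph{fixed} otherwise. All faces of a fixed cell are
fixed. Let $W$ be the union of the free cubes. Then $G\subset W\subset A$, and
$\partial W$ consists of fixed cells. A free cube with a vertex outside $Z$ lies
in $\{|d-5m\ell|\le\ell\}$. Consequently all fixed cells that meet $W$ lie in
$\Sigma_m$. When $Q\ve_n<h$, they cover $W^{Q\ve_n}\setminus W$.

We put $v=u_n$ on the fixed cells, and we now define $v$ on the free ones. On the
edges of $W$ it will have the form $\rho e^{i\Phi}$, with $\Phi$ continuous. On the
fixed vertices and fixed edges of $W$, which belong to $\Gamma$, take
$\Phi=\vartheta_n$. At $x\in Z$, take
\begin{equation*}
\Phi(x)=c_n+\sqrt{E_n}\,\psi'(x)\,,\qquad\rho(x)=1\,.
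\end{equation*}
On a free edge $\sigma$, let $\Phi$ be affine. Let $\rho=1$ on $\sigma$, except near
an endpoint $x\notin Z$, where $\rho$ passes linearly from $|u_n(x)|$ to $1$ over a
length $\ve_n$. Such an endpoint occurs only if $\sigma\subset\Sigma_m$, and
$\psi'=\psi$ on $\Sigma_m$. From \eqref{eq:lift} and \eqref{eq:mod} we obtain, for
every free edge,
\begin{equation}\label{eq:edge}
E_{\ve_n}(v;\sigma)\le CE_n\int_\sigma|\nabla\psi'|^2
+C\,\mathbf 1_{\{\sigma\subset\Sigma_m\}}E_{\ve_n}(u_n;\sigma)+o(E_n)\,.
\end{equation}

We then fill the free cells of dimension $2,3,\dots,N$, in this order, by
Lemma~\ref{lem:cell}. On the boundary of a free $2$-cell, the phase required by
that lemma is $\Phi$. The resulting map is in $H^1$ and equals $u_n$ outside $W$.
Each cell lies in at most $2^N$ cubes. So, by induction on the dimension,
\begin{equation*}
E_{\ve_n}(v;W^{Q\ve_n})\le C\sum_{\text{free edges }\sigma}h^{N-1}E_{\ve_n}(v;\sigma)
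+C\sum_{\sigma\subset\Sigma_m}\mathcal E_n(\sigma)\,.
\end{equation*}
Inserting \eqref{eq:edge}, \eqref{eq:g2} and \eqref{eq:layer}, and using
\eqref{eq:Q}, we arrive at
\begin{equation*}
E_{\ve_n}(u_n;G)\le Q\,E_{\ve_n}(v;W^{Q\ve_n})
\le CQE_n\Big(\int_A|\nabla\psi'|^2+\frac1M+o(1)\Big)\,.
\end{equation*}

Divide by $E_n$ and let $n\to\infty$. Then let $h\to0$, so that $M\to\infty$. This
gives $\mu(\operatorname{int}G)\le CQ\int_A|\nabla\psi'|^2$. Letting $G$ exhaust $A$
proves \eqref{eq:prop}.
\end{proof}

\section{Proof of the theorems}

We first show that the energy decays wherever the limiting vorticity vanishes.

\begin{lemma}\label{lem:decay}
There are $C_*$ and $\alpha>0$, depending only on $N$ and $Q$, with the following
property. Let $u_n$ be $Q$-minimizers of $E_{\ve_n}$ in $B_1$, with $\ve_n\to0$,
$E_{\ve_n}(u_n;B_1)\le L|\ln\ve_n|$ and $\curl j(u_n)\to0$ as distributions. Then,
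for each $s\in(0,1/4]$ and all large $n$,
\begin{equation}\label{eq:decay}
E_{\ve_n}(u_n;B_s)\le C_*\,s^{N-2+2\alpha}E_{\ve_n}(u_n;B_1)\,.
\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:decay} fails along a subsequence. Then $E_n>0$, and we may
apply Lemma~\ref{lem:split}, and Proposition~\ref{prop} with $K=\emptyset$. By
\eqref{eq:lsc} and \eqref{eq:prop}, $\psi$ satisfies \eqref{eq:qmin} with
$Q'=2C_NQ$. Also $\int_{B_1}|\nabla\psi|^2\le2$. Now use \eqref{eq:prop} with
$\zeta=0$, followed by Lemma~\ref{lem:DG}:
\begin{equation*}
\limsup_{n\to\infty}\frac{E_{\ve_n}(u_n;B_s)}{E_n}\le\mu(B_{2s})
\le C_NQ\int_{B_{2s}}|\nabla\psi|^2\le C(N,Q)\,s^{N-2+2\alpha}\,.
\end{equation*}
This is a contradiction if $C_*>C(N,Q)$.
\end{proof}

The decay can be iterated down to the size of a vortex core.

\begin{lemma}\label{lem:iter}
There are positive constants $\eta$, $R_0$ and $C$, depending only on $N$ and $Q$,
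such that every $Q$-minimizer of $E$ in $B_R$, with $R\ge R_0$ and
$E(u;B_R)\le\eta R^{N-2}\ln R$, satisfies
\begin{equation}\label{eq:iter}
E(u;B_r)\le C\,(r/R)^{N-2+\alpha}E(u;B_R)\qquad\text{for }1\le r\le R\,.
\end{equation}
\end{lemma}

\begin{proof}
Fix $\theta\in(0,1/4]$ with $C_*\theta^\alpha\le1$. We claim that, for suitable
$\eta$ and $R_0$, every $Q$-minimizer in a ball $B_r$ with $r\ge R_0$ satisfies
\begin{equation}\label{eq:step}
E(u;B_r)\le\eta r^{N-2}\ln r\ \Longrightarrow\
E(u;B_{\theta r})\le\theta^{N-2+\alpha}E(u;B_r)\,.
\end{equation}
If not, rescaling gives $Q$-minimizers $u_n$ of $E_{\ve_n}$ in $B_1$, with
$\ve_n\to0$ and $E_n=o(|\ln\ve_n|)$, which violate \eqref{eq:decay} for $s=\theta$.
By Lemma~\ref{lem:JS} their limiting vorticity is zero. This contradicts
Lemma~\ref{lem:decay}.

Enlarge $R_0$ so that $\theta^\alpha\ln r\le\ln(\theta r)$ for $r\ge R_0$. Then the
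conclusion of \eqref{eq:step} implies its hypothesis at the radius $\theta r$.
Hence $E(u;B_{\theta^kR})\le\theta^{k(N-2+\alpha)}E(u;B_R)$ as long as
$\theta^{k-1}R\ge R_0$. Since $E(u;B_r)$ is nondecreasing in $r$, \eqref{eq:iter}
follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:S}]
Let $\eta$ be as in Lemma~\ref{lem:iter}. Let $S'$ be the set of $x\in\Omega$ such
that $\nu(B_r(x))\ge\eta r^{N-2}$ whenever $B_r(x)\Subset\Omega$. We show that
$S'=S$.

If $x\notin S'$, there are radii $r'<r$ with $B_r(x)\Subset\Omega$ and
$\nu(\overline B_r(x))<\eta(r')^{N-2}$. For large $n$, the rescaled
Lemma~\ref{lem:iter} then applies in all the balls $B_{r'}(x')$ with
$x'\in B_{r-r'}(x)$. It gives
\begin{equation}\label{eq:morrey}
E_{\ve_n}(u_n;B_s(x'))\le C(r')^{-\alpha}s^{N-2+\alpha}|\ln\ve_n|
\qquad\text{for }\ve_n\le s\le r'\,.
\end{equation}
In the limit, $\nu(B_s(x'))\le C(r')^{-\alpha}s^{N-2+\alpha}$. So $\nu$ vanishes on
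subsets of $B_{r-r'}(x)$ of $\sigma$-finite $\HH^{N-2}$ measure. Since $T$ is
rectifiable and $\pi|T|\le\nu$, we get $T=0$ in that ball. Thus $x\notin S$.

Conversely, if $x\notin S$, then $T=0$ in some ball $B_r(x)\Subset\Omega$. By
Lemma~\ref{lem:decay},
$\nu(B_{sr}(x))\le C_*s^{N-2+2\alpha}\nu(\overline B_r(x))$ for $s\le1/4$. Taking
$s$ small shows that $x\notin S'$. This proves (i). Choosing $s=\ve_n$ in
\eqref{eq:morrey} proves (iii).

For (ii), let $\mathcal M\subset S$ be a rectifiable Borel set that carries $T$ and
on which the multiplicity is at least $1$. It suffices to show that
\begin{equation}\label{eq:null}
\HH^{N-2}(S\setminus\mathcal M)=0\,.
\end{equation}
By the density theorems for Radon measures \cite[\S3]{Si}, $\HH^{N-2}$-almost every
$x\notin\mathcal M$ satisfies, for some $L'=L'(x)<\infty$,
\begin{equation*}
\lim_{r\to0}r^{2-N}|T|(B_r(x))=0\,,\qquad
\limsup_{r\to0}r^{2-N}\nu(\overline B_r(x))<L'\,.
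\end{equation*}
Suppose that such a point belongs to $S$. Fix $s\le1/4$ with
$C_*L's^{2\alpha}<\eta/2$, and let $r_k\to0$. The maps $v_k=u_{n_k}(x+r_k\,\cdot)$
are $Q$-minimizers of $E_{\ve_k'}$ in $B_1$, where $\ve_k'=\ve_{n_k}/r_k$. If $n_k$
grows fast enough, then $\ve_k'\to0$ and $\curl j(v_k)\to0$ as distributions.
Moreover, using (i), we can ensure that
\begin{equation*}
E_{\ve_k'}(v_k;B_1)\le L'|\ln\ve_k'|\,,\qquad
E_{\ve_k'}(v_k;B_s)\ge\frac\eta2\,s^{N-2}|\ln\ve_k'|\,.
\end{equation*}
This contradicts Lemma~\ref{lem:decay}, and \eqref{eq:null} follows.

Finally we prove (iv). The uniform convergence of $|u_n|$ follows from (iii) and
Lemma~\ref{lem:point}. It remains to see that each ball $B\subset\Omega$ centred on
$S$ meets $\{|u_n|\le1/2\}$ for all large $n$. Otherwise $|u_n|>1/2$ in $B$ along a
subsequence. Then $u_n/|u_n|\in H^1(B;S^1)$, so $\curl j(u_n/|u_n|)=0$ in $B$, while
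\begin{equation*}
\big\|j(u_n)-j(u_n/|u_n|)\big\|_{L^1(B)}\le C\ve_nE_{\ve_n}(u_n;B)\to0\,.
\end{equation*}
Hence $T=0$ in $B$, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:Q}]
For $N\ge4$ take $\gamma_0=\eta$. Then \eqref{eq:iter} gives
$E(u;B_1)\le C\eta R^{-\alpha}\ln R$, which is at most $\lambda$ for large $R$.

Now let $N=3$ and $\gamma<2\pi$, and suppose that the assertion fails. After
rescaling we find $Q$-minimizers $u_n$ of $E_{\ve_n}$ in $B_1$, with $\ve_n\to0$ and
\begin{equation*}
E_{\ve_n}(u_n;B_1)\le\gamma|\ln\ve_n|\,,\qquad
\ve_n^{-1}E_{\ve_n}(u_n;B_{\ve_n})>\lambda\,.
\end{equation*}
Pass to a subsequence with limits $\nu$ and $T$. By Theorem~\ref{th:S}\,(iii), the
origin belongs to $S$. By Lemma~\ref{lem:JS}, $|T|(B_1)\le\gamma/\pi<2$.

We look for a sphere that avoids $S$. By \eqref{eq:null} and the slicing theorem
\cite[\S28]{Si}, for almost every $\rho\in(0,1)$ the set $S\cap\partial B_\rho$ is
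finite, and the slice $\partial(T\llcorner B_\rho)$ gives each of its points a
nonzero integer multiplicity. These multiplicities add up to zero. So
$S\cap\partial B_\rho$ is either empty or has at least two points. On the other
hand,
\begin{equation*}
\int_0^1\#(S\cap\partial B_\rho)\,d\rho\le|T|(B_1)<2\,.
\end{equation*}
Hence $S\cap\partial B_\rho=\emptyset$ for some $\rho\in(0,1)$. We rescale $B_\rho$
to $B_1$ and keep the same notation. Now $S$ is a nonempty compact subset of $B_1$
of finite length.

The cone $K=\{tx:x\in S,\ 0\le t\le1\}$ is compact and star-shaped, and it has zero
Lebesgue measure. Apply Proposition~\ref{prop} with $\zeta=0$, and let $A$ decrease
to $K$. We get
\begin{equation*}
\mu(K)\le C_NQ\int_K|\nabla\psi|^2=0\,.
\end{equation*}
Since $E_n=O(|\ln\ve_n|)$, the measure $\nu$ is bounded by a multiple of $\mu$. Thus
$\pi|T|(B_1)=\pi|T|(K)\le\nu(K)=0$. This contradicts $0\in S$.

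For the last assertion, choose $\gamma<\gamma_0$ larger than the lower limit. Fix
$x\in\R^N$. There are radii $R_k\to\infty$ with
$E(u;B_{R_k}(x))\le\gamma R_k^{N-2}\ln R_k$. Hence $E(u;B_1(x))\le\lambda$ for every
$\lambda>0$. So the energy vanishes identically, and $u$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eta}]
By \eqref{eq:coef} we have $E_\ve\le F_\ve\le\Lambda E_\ve$. So $u(\ve\,\cdot)$ is a
$\Lambda$-minimizer of $E$ in $B_R$, where $R=1/\ve$, and its energy is at most
$\gamma R^{N-2}\ln R$. It also minimizes $F_1$ for the rescaled coefficients, which
still satisfy \eqref{eq:coef}. Apply Theorem~\ref{th:Q} with the constant
$\lambda'$ of Lemma~\ref{lem:point}, and then that lemma.
\end{proof}

For the XY model we pass to a continuum energy by interpolation, as in Alicandro
and Cicalese~\cite{AC}. The next lemma is proved in the appendix.

\begin{lemma}\label{lem:XY}
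Let $w$ be a ground state, and let $u:\R^N\to\C$ be its interpolation that is
multilinear on each lattice cube. For every $\ve\ge1$, the map $u$ is a
$Q$-minimizer of $E_\ve$ in $\R^N$, with $Q=Q(N,\Lambda,\ve)$, and
\begin{equation}\label{eq:XY}
E_\ve(u;B_R)\le\big(1+C_N\ve^{-2}\big)\,H(w;B_{R+\sqrt N})\,.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Corollary~\ref{cor:XY}]
Let $\gamma=\liminf_{R\to\infty}H(w;B_R)/(R^{N-2}\ln R)$. The map $u(\ve\,\cdot)$ is
a non-constant $Q$-minimizer of $E$. By Theorem~\ref{th:Q} and \eqref{eq:XY},
$(1+C_N\ve^{-2})\gamma\ge\gamma_0(N,Q)$. For $N\ge4$, take $\ve=1$. For $N=3$, the
right-hand side equals $2\pi$ for every $Q$, and we let $\ve\to\infty$.
\end{proof}

\section*{Appendix. Proof of Lemma~\ref{lem:XY}}

\begin{proof}
For a lattice cube $P$, let $h(P)$ be the sum of $|w_x-w_y|^2$ over its edges. By
Jensen's inequality, $\int_P|\nabla u|^2\le2^{1-N}h(P)$. If $x$ is a vertex of $P$,
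then $0\le1-|u|^2\le2|u-w_x|\le C_N\sqrt{h(P)}$ on $P$. Each edge belongs to
$2^{N-1}$ cubes and $J_{xy}\ge1$, so \eqref{eq:XY} follows.

From now on $C$ depends on $N$, $\Lambda$ and $\ve$. Let $v=u$ outside a compact set
$W$. We may assume that $v$ has locally finite energy. Let
$Y=\Z^N\cap W^{\sqrt N}$. This set contains all vertices of the cubes that meet
$W$. For $x\in Y$, put
\begin{equation*}
B^x=B_{3\sqrt N}(x)\,,\qquad\kappa_x=E_\ve(v;B^x)\,,
\end{equation*}
and let $w'_x$ be a point of $S^1$ nearest to the mean of $v$ on $B^x$. Outside $Y$,
set $w'=w$. Poincar\'e's inequality and the bound on the potential term give
\begin{equation*}
\int_{B^x}|v-w'_x|^2\le C\kappa_x\qquad\text{for }x\in Y\,.
\end{equation*}

Let $x\in Y$, and let $y$ be a neighbour of $x$. If $y\in Y$, then $B^x\cap B^y$
contains a unit ball, so $|w'_x-w'_y|^2\le C(\kappa_x+\kappa_y)$. If $y\notin Y$, take
a cube $P$ with vertex $y$. It lies in $B^x$ and does not meet $W$. So $v=u$ is
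multilinear on $P$, and
\begin{equation*}
|w'_y-w'_x|^2=|u(y)-w'_x|^2\le C\int_P|u-w'_x|^2\le C\kappa_x\,.
\end{equation*}
Now sum over the edges with at least one end in $Y$, and use that $w$ is a ground
state:
\begin{equation*}
E_\ve(u;W)\le C\sum J_{xy}|w_x-w_y|^2\le C\sum J_{xy}|w'_x-w'_y|^2
\le C\,E_\ve\big(v;W^{4\sqrt N}\big)\,.
\end{equation*}
This is \eqref{eq:Q} with $Q=\max(C,4\sqrt N)$.
\end{proof}

\end{document}
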